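\documentclass[fleqn,a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\wind}{\operatorname{wind}}

\title{A trichotomy for Vorono\"\i\ cells in infinitely large maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask how many of the Vorono\"\i\ cells of finitely many vertices can be infinite in an infinite random map of the plane.
We assume only that the map is unimodular and ergodic, and that its root face has finite expected degree.
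We prove that at most two cells are infinite, unless the map is hyperbolic or has a normed plane as its scaling limit.
In the first exceptional case arbitrarily many cells can be infinite, and in the second at least four.
Thus three infinite cells in a local limit of planar maps force exactly quadratic volume growth and a shape theorem.
The proof shows that three infinite cells imply a Euclidean isoperimetric inequality, and that this inequality produces a stationary system of coordinates on the map.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{G17b}, Guitter considered two vertices at a fixed distance in a uniform planar quadrangulation whose volume tends to infinity.
He found that one of their Vorono\"\i\ cells stays finite, and computed the limiting law of its rescaled volume.
This contrasts with the case of two independent uniform vertices, whose cells are both macroscopic \cite{Cha,G17a}.
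He also conjectured that the tails of this law have a form shared by other universality classes of maps, in which no exact enumeration is available.
Any such extension depends on a more basic question: \emph{in an infinitely large random map, how many Vorono\"\i\ cells can be infinite?}

The known answers depend strongly on the model.
In the uniform infinite quadrangulation the answer is one, by the confluence of geodesic rays proved by Curien, M\'enard and Miermont \cite{CMM}.
Geodesics are also confluent in continuum Liouville quantum gravity \cite{GwM}.
In first-passage percolation on $\Z^2$, on the other hand, two competing infections can both survive \cite{HP,GaM}, and Hoffman \cite{Hof} showed that four can, for a wide class of stationary weights.
These proofs use respectively a bijection with labelled trees, the Gaussian free field and the translations of the lattice.
A general random map has none of these structures.

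This paper treats the question for general \emph{unimodular} maps of the plane, a class which includes those obtained as local limits of finite maps with a uniform root.
Angel, Hutchcroft, Nachmias and Ray \cite{AHNR} divided these maps into \emph{hyperbolic} and \emph{parabolic} ones, the latter being the local limits of finite planar maps.
Their dichotomy puts the square lattice and the uniform infinite quadrangulation in the same class.
We shall see that Vorono\"\i\ cells split this class in two.

Let $K$ be the supremum of the number of infinite cells, over all finite sets of sources and all choices of delays as in \cite{Mie} and \cite[Section 5]{G17b}.
Call a map \emph{flat} if, up to sets of arbitrarily small density, it looks at large scales like a normed plane with its Lebesgue measure.
Precise definitions are given in Section~\ref{sec:setting}.

\begin{theorem}\label{thm:main}
Let $M$ be an ergodic unimodular plane map whose root face has finite expected degree.
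Exactly one of the following holds almost surely:
\begin{itemize}
\item[$(\mathrm{T}_1)$] $M$ is hyperbolic and $K=\infty$;
\item[$(\mathrm{T}_2)$] $M$ is flat and $K\geq 4$;
\item[$(\mathrm{T}_3)$] $K\leq 2$.
\end{itemize}
\end{theorem}

In particular $K$ is never equal to $3$.
The main content is a converse to Hoffman's theorem: if three cells coexist in a parabolic map, then this map must carry a stationary system of planar coordinates and obey a shape theorem.
No independence, Markov property or growth estimate is assumed.
Both $K=1$ and $K=2$ occur, and the moment assumption cannot be replaced by one of lower order.

Balls in a flat map have volume asymptotic to a constant times $R^2$.
This gives the following criterion, for which ergodicity is not needed.

\begin{corollary}\label{cor:growth}
Let $M$ be a parabolic unimodular plane map whose root face has finite expected degree, and let $o$ be its root vertex.
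Almost surely, either $|B(o,R)|/R^2$ converges to a finite positive limit, or $K\leq 2$.
In the latter case, among any three geodesic rays there are two which are both met infinitely often by a common geodesic ray.
\end{corollary}

For instance, $K\leq 2$ for the spanning-tree-weighted map and for the mated-CRT maps of every parameter $\gamma\in(0,2)$, simply because their growth exponent exceeds $2$.

Several ideas come from earlier work.
The area functional of Section~\ref{sec:iso} is a discrete relative of the one which Ivanov \cite{Iva} built from distances to the boundary of a disc; see \cite{Cos} for a discrete theory of such areas and \cite{FMW} for a related quadratic bound on distance patterns in planar graphs.
The use of an extremal cycle in Section~\ref{sec:quad} is in the spirit of Bowditch's proof \cite{Bow} of Gromov's isoperimetric gap theorem.
Sections~\ref{sec:norm} and~\ref{sec:four} adapt arguments from first-passage percolation \cite{Boi,GaM,Hof}, and Section~\ref{sec:hyp} uses tessellations of vanishing intensity, as in \cite{BCP,DK}.
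We also mention that Benjamini and Tim\'ar \cite{BT} embed amenable one-ended unimodular planar graphs invariantly in the plane.
Those embeddings need not reflect graph distances, which are the issue here.

Here is the plan.
Section~\ref{sec:setting} gives the definitions and a more detailed statement for parabolic maps.
Section~\ref{sec:three} is deterministic: it shows that three infinite cells imply an isoperimetric inequality.
Section~\ref{sec:rigid} derives flatness from this inequality.
Section~\ref{sec:coex} constructs infinite cells in flat and in hyperbolic maps.
Section~\ref{sec:examples} compares the theorem with explicit examples, and Section~\ref{sec:conclusion} lists what remains open.
One technical construction is deferred to Appendix~\ref{app:grid}.

\section{Vorono\"\i\ cells in unimodular maps}\label{sec:setting}

\subsection{Unimodular plane maps}

A \emph{plane map} is an infinite connected graph, possibly with loops and multiple edges, embedded in the plane so that every compact set meets finitely many edges and every face is bounded.
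We write $V$ for its vertex set, $d$ for the graph distance and $B(v,R)$ for the set of vertices within distance $R$ of $v$.
A \emph{dart} is an oriented edge.
A dart $e$ has a tail $e^-$ and a face $f(e)$ on its left.
The degree $|f|$ of a face is the number of darts with $f(e)=f$.
If $\Delta$ is a union of faces, then $e\in\Delta$ means $f(e)\subset\Delta$.

A random plane map $M$ with a root dart $\rho$ is \emph{unimodular} if it satisfies the mass transport principle
\begin{equation*}
\E\sum_e t(M,\rho,e)=\E\sum_e t(M,e,\rho)
\end{equation*}
for every measurable isomorphism-invariant function $t\geq0$.
It is \emph{ergodic} if events which do not depend on the root are trivial.
We put $o=\rho^-$.
Biasing the law by $1/\deg o$ gives a unimodular vertex-rooted map with finite expected degree, as considered in \cite{AL,AHNR}.
Its average curvature is a positive multiple of
\begin{equation*}
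\chi=\E\left[\frac{1}{\deg o}-\frac12+\frac{1}{|f(\rho)|}\right].
\end{equation*}
The map is \emph{parabolic} if $\chi=0$ and \emph{hyperbolic} if $\chi<0$.
We use the following facts about ergodic maps, from \cite[Theorem 1]{AHNR} and \cite[Section 8]{AL}:
\begin{itemize}
\item[$(\mathrm{D}_1)$] $\chi\leq0$;
\item[$(\mathrm{D}_2)$] if every subtree of $M$ is amenable, in particular if $M$ has polynomial volume growth, then $M$ is parabolic;
\item[$(\mathrm{D}_3)$] a parabolic map is hyperfinite: for every $\epsilon>0$ there is a random set of edges, jointly unimodular with $M$ and containing the root edge with probability at most $\epsilon$, whose removal leaves only finite components.
\end{itemize}

Consider a random family of finite non-empty sets $Q$ of darts, jointly unimodular with $M$, and suppose that each $Q$ carries an amount $g(Q)$.
The \emph{density} of these amounts is
\begin{equation*}
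\Big\langle\sum_Q g(Q)\Big\rangle=\E\sum_{Q\ni\rho}\frac{g(Q)}{\#Q}\ .
\end{equation*}
By mass transport, the density is unchanged if each amount is spread over other darts by a rule which ignores the root.
Vertices, edges and faces are identified with their sets of darts.
For example, $\langle\sum_f|f|^2\rangle=\E|f(\rho)|$, and $\chi$ is the density of vertices, minus that of edges, plus that of faces.

\subsection{Infinite cells and Busemann functions}

Given sources $v_1,\dots,v_k\in V$ and delays $\theta_1,\dots,\theta_k\in\R$, the Vorono\"\i\ cell of $v_i$ is
\begin{equation*}
\cC_i=\{x\in V:\ d(x,v_i)+\theta_i<d(x,v_j)+\theta_j\ \hbox{ for all } j\neq i\}\ .
\end{equation*}
It contains every geodesic from $v_i$ to any of its points, so it is connected.
We let $K$ be the supremum of the number of infinite cells over all such data.
For an ergodic map, $K$ is almost surely constant.

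A \emph{Busemann function} of a geodesic ray $\gamma$ is a function
\begin{equation*}
b(x)=c+\lim_{t\to\infty}\big(d(x,\gamma(t))-t\big)\ ,\qquad c\in\R\ .
\end{equation*}
It is $1$-Lipschitz and takes values in $c+\Z$.
The sequence in the limit is a bounded non-increasing sequence of integers, so for each $x$
\begin{equation}\label{eq:calib}
b(x)=d(x,\gamma(t))+b(\gamma(t))\qquad\hbox{for all large } t\ .
\end{equation}
Given Busemann functions $b_1,\dots,b_k$ of rays $\gamma_1,\dots,\gamma_k$, we define their \emph{basins} by
$\cB_i=\{x:\ b_i(x)<b_j(x)\hbox{ for all }j\neq i\}$.

\begin{lemma}\label{lem:dual}
\begin{itemize}
\item[(i)] If $x\in\cB_i$ and $t$ is large, every geodesic from $x$ to $\gamma_i(t)$ lies in $\cB_i$, and $b_i$ decreases by one at each of its steps. Hence a non-empty basin is connected and contains a tail of its ray.
\item[(ii)] If $x_i\in\cB_i$ for every $i$, the sources $x_i$ with delays $\theta_i=-b_i(x_i)$ all have infinite cells.
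\item[(iii)] If $K\geq k$, there are $k$ Busemann functions with non-empty basins.
\item[(iv)] $K$ is the number, finite or infinite, of Busemann functions up to additive constants.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:calib}, $b_i$ decreases by one at each step, while every $b_j$ decreases by at most one.

(ii) For $a=\gamma_i(t)$ with $t$ large and $j\neq i$, equation \eqref{eq:calib} gives
\begin{equation}\label{eq:swap}
\big(d(a,x_j)+\theta_j\big)-\big(d(a,x_i)+\theta_i\big)=b_i(x_j)-b_j(x_j)>0\ .
\end{equation}

(iii) By local finiteness, an infinite cell $\cC_i$ contains a geodesic ray $\gamma_i$ starting at $v_i$.
Let $b_i$ be its Busemann function with $c=-\theta_i$.
For $j\neq i$ and $t$ large we have $b_j(v_i)=d(v_i,\gamma_j(t))-t-\theta_j>-\theta_i=b_i(v_i)$, so $v_i\in\cB_i$.

(iv) One inequality follows from (iii).
Conversely, let $b_1,\dots,b_k$ have non-constant differences.
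Choose a finite set on which none of these differences is constant, and shift each $b_i$ so that its sum over this set vanishes.
Each difference $b_j-b_i$ is then positive at some vertex, hence at $\gamma_i(t)$ for all large $t$ by \eqref{eq:calib}.
All the basins are therefore non-empty, and (ii) applies.
\end{proof}

If two rays share a Busemann function $b$, then by \eqref{eq:calib} we may travel from one to the other and back infinitely often while decreasing $b$ at each step.
The resulting path is a geodesic ray.
This explains the last sentence of Corollary~\ref{cor:growth}.

\subsection{Flat maps}

We say that a plane map is \emph{flat} if there are a norm $\|\cdot\|$ on $\R^2$, a constant $\lambda\in(0,\infty)$ and a Lipschitz map $F:V\to\R^2$ with the following properties.
\begin{itemize}
\item[$(\mathrm{F}_1)$] As $R\to\infty$, the measures $R^{-2}\sum_{v\in V}\delta_{F(v)/R}$ converge vaguely to $\lambda\Leb$.
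\item[$(\mathrm{F}_2)$] For every $\epsilon>0$ there are $V_\epsilon\subset V$ and $C_\epsilon<\infty$ such that
\begin{equation*}
\big|\,d(v,v')-\|F(v)-F(v')\|\,\big|\leq\epsilon\,\|F(v)-F(v')\|+C_\epsilon\qquad (v,v'\in V_\epsilon)\ ,
\end{equation*}
and such that, for all large $R$,
\begin{equation*}
\begin{split}
&\#\{v\notin V_\epsilon:\ \|F(v)\|\leq R\}\leq\epsilon R^2\ ,\\
&\Leb\{p:\ \|p\|\leq R,\ \operatorname{dist}(p,F(V_\epsilon))>C_\epsilon\}\leq\epsilon R^2\ .
\end{split}
\end{equation*}
\end{itemize}
Since $F$ is Lipschitz, $\|F\|=O(R)$ on $B(o,R)$.
Moreover $d(o,v)$ differs from $\|F(v)\|$ by at most $\epsilon\|F(v)\|+O(1)$ on $V_\epsilon$.
Letting $R\to\infty$ and then $\epsilon\to0$ gives
\begin{equation}\label{eq:volume}
|B(o,R)|\underset{R\to\infty}{\sim}\lambda\,\Leb\{\|p\|\leq1\}\,R^2\ .
\end{equation}
For the same reasons, the distances between $o$ and any fixed number of independent uniform vertices of $B(o,R)$, divided by $R$, converge jointly in law to the distances between $0$ and independent uniform points of the unit ball of $\|\cdot\|$.
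It is in this sense that a flat map has a normed plane as its scaling limit.

\begin{theorem}\label{thm:equiv}
Let $M$ be an ergodic parabolic unimodular plane map with $\E|f(\rho)|<\infty$.
The following almost sure statements are equivalent.
\begin{itemize}
\item[(a)] $K\geq3$.
\item[(b)] There are a constant $C_0$ and a non-empty set $\cS$ of faces, determined measurably by the unrooted map, such that every simple cycle of length $L$ encloses at most $C_0L^2$ faces of $\cS$.
\item[(c)] $M$ is flat.
\item[(d)] There are four vertices whose Vorono\"\i\ cells, without delays, are all infinite.
\end{itemize}
\end{theorem}

Clearly (d) implies (a).
We prove (a)$\Rightarrow$(b) in Section~\ref{sec:three}, (b)$\Rightarrow$(c) in Section~\ref{sec:rigid} and (c)$\Rightarrow$(d) in Section~\ref{sec:four}.
In Section~\ref{sec:hyp} we show that hyperbolic maps have $K=\infty$.
Flat maps are parabolic by \eqref{eq:volume} and $(\mathrm{D}_2)$, so Theorem~\ref{thm:main} follows.
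So does Corollary~\ref{cor:growth}, since by $(\mathrm{D}_1)$ almost every ergodic component of a parabolic map is parabolic.

\section{Maps with three infinite Vorono\"\i\ cells}\label{sec:three}

In this section $M$ is a deterministic plane map.
We call a face \emph{triple} if three of its vertices, with suitable delays, have three infinite cells.
We show that $K\geq3$ implies statement (b) for the set $\cS$ of triple faces, with $C_0=2$.

\subsection{Bringing the three sources onto one face}

\begin{proposition}\label{prop:triple}
If $K\geq3$, there is a triple face.
\end{proposition}

\begin{proof}
Take Busemann functions $b_1,b_2,b_3$ with non-empty basins.
After a small perturbation their constants are distinct modulo $1$, so that the basins partition $V$.
We may also assume that $\gamma_i\subset\cB_i$.
By Lemma~\ref{lem:dual}(ii), a face incident to all three basins is triple.

\smallskip
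$\bullet$ {\bf The basins are pairwise adjacent.}
Suppose that no face is incident to all three, and let $E_{12}$ be the set of edges between $\cB_1$ and $\cB_2$.
Every face contour then uses an even number of edges of $E_{12}$, counted with multiplicity.
The same holds for every closed walk, since a closed walk is a sum of face contours modulo $2$.
But the basins are connected and pairwise adjacent, so some closed walk visits them in turn and uses exactly one edge of $E_{12}$.
This is a contradiction.

\smallskip
$\bullet$ {\bf Two basins, say $\cB_1$ and $\cB_3$, are not adjacent.}
We shall replace $b_3$ by a new function so as to return to the first case.
Join $\gamma_1$ to $\gamma_3$ by a shortest path $P$.
Together with two tails of these rays, $P$ forms a bi-infinite simple path, which divides the plane into two closed half-planes.
A tail of $\gamma_2$ lies in the interior of one of them.
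Let $H$ be the other one.

The half-plane $H$ contains paths from $\gamma_1$ to $\gamma_3$ avoiding any given finite set of vertices.
Indeed, join the two tails by a curve far away in $H$ and follow the contours of the faces of $H$ which it meets.
Such a path can only leave $\cB_1$ by entering $\cB_2$.
We thus find infinitely many distinct vertices $y_n\in\cB_2\cap H$, each with a neighbour $y_n'\in\cB_1$.

For $t$ large, a geodesic from $y_n$ to $\gamma_2(t)$ stays in $\cB_2$ and leaves $H$.
It avoids $\gamma_1$ and $\gamma_3$, so it meets $P$.
Along a subsequence, these geodesics all pass through the same vertex $x\in P$, and their reversed portions from $x$ to $y_n$ converge to a geodesic ray $\gamma_4$.
The function $b_2$ increases by one at each step of these portions.
Let $b_4$ be a Busemann function of $\gamma_4$.
For fixed $s$ and large $n$ the portion passes through $\gamma_4(s)$, so that
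\begin{equation*}
(b_4-b_2)(y_n)\leq(b_4-b_2)(\gamma_4(s))=(b_4-b_2)(x)-2s\ .
\end{equation*}
Hence $(b_4-b_2)(y_n)\to-\infty$.

Choose the constant in $b_4$ distinct modulo $1$ from the other two, and let $\cB_1',\cB_2',\cB_4'$ be the basins of $(b_1,b_2,b_4)$.
If this constant is large enough, then $y_1'\in\cB_1'$ and $y_1\in\cB_2'$, so these two basins are adjacent.
For $n$ large, both $y_n$ and $y_n'$ lie in $\cB_4'$, because $b_2(y_n)<b_1(y_n)$ and all the functions are $1$-Lipschitz.
The connected set $\cB_1$ is contained in $\cB_1'\cup\cB_4'$ and meets both parts, so $\cB_1'$ and $\cB_4'$ are adjacent.
Using $\cB_2$ in the same way, $\cB_2'$ and $\cB_4'$ are adjacent.
The first case now applies.
\end{proof}

\subsection{An isoperimetric inequality for triple faces}\label{sec:iso}

The idea is to measure the set of delays for which three cells all reach a given cycle.
Counted with signs, this measure obeys a Stokes formula.

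\begin{proposition}\label{prop:iso}
A simple cycle of length $L$ encloses at most $2L^2$ triple faces.
\end{proposition}

\begin{proof}
Let $\Delta$ be the closed disc bounded by the cycle.
View its edges as intervals of length one, and let $d_\Delta$ be the path metric of the resulting finite metric graph.
Parametrize the cycle counterclockwise by arc length as $\sigma(s)$, $s\in\R/L\Z$, with vertices at integer times.
For vertices $x,y,z$ of $\Delta$, put
\begin{equation*}
\begin{split}
&D_x(s)=d_\Delta(x,\sigma(s))\ ,\qquad \beta(x,y)=\oint D_x\,dD_y=-\beta(y,x)\ ,\\
&\Omega(x,y,z)=\beta(x,y)+\beta(y,z)+\beta(z,x)\ .
\end{split}
\end{equation*}
Note that $\Omega=0$ if two of the three vertices coincide.
In terms of the closed plane curve $\Phi=(D_y-D_x,\,D_z-D_x)$, we have
\begin{equation}\label{eq:area}
\Omega(x,y,z)=\oint\Phi_1\,d\Phi_2=\int_{\R^2}\wind(\Phi,p)\,dp\ .
\end{equation}

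We first compute the winding number for distinct $x,y,z$.
Call $p$ \emph{generic} if none of $p_1$, $p_2$, $p_1-p_2$ is an integer.
Generic points form a disjoint union of open triangles of area $1/2$.
Give the sources $x,y,z$ the delays $0,-p_1,-p_2$, and consider their cells in the metric graph $(\Delta,d_\Delta)$.
Each of $D_x(s),D_y(s),D_z(s)$ lies in $s+\Z$ or in $-s+\Z$.
For generic $p$, ties on $\sigma$ therefore occur at finitely many points and never involve all three sources.
The point $\sigma(s)$ lies in the cell of $x$, $y$ or $z$ according as the argument of $\Phi(s)-p$ lies in $(0,\pi/2)$, $(\pi/2,5\pi/4)$ or $(5\pi/4,2\pi)$.

Read the cyclic word formed by the successive cells met along $\sigma$.
The cells are disjoint and path-connected in a disc, so no two letters alternate as in $x\cdots y\cdots x\cdots y$.
Up to renaming the letters, the word is thus $x$, $xy$, $xyzy$ or $xyz$.
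It follows that $\wind(\Phi,p)$ equals $1$ for the word $xyz$, equals $-1$ for the word $xzy$, and vanishes otherwise.
We draw three consequences.

\smallskip
$\bullet$ {\bf An upper bound.}
The curve $\Phi$ stays in the parallelogram $|\Phi_1|\leq d_\Delta(x,y)$, $|\Phi_2-\Phi_1|\leq d_\Delta(y,z)$.
Hence
\begin{equation}\label{eq:upper}
|\Omega(x,y,z)|\leq4\,d_\Delta(x,y)\,d_\Delta(y,z)\ .
\end{equation}

\smallskip
$\bullet$ {\bf Positivity on a face.}
Let $x,y,z$ be distinct vertices sitting at three corners, in counterclockwise order, of a face of $\Delta$.
Suppose that all three cells meet $\sigma$, and pick any point of $\sigma$ in each.
Join an interior point of the face to the three corners, and continue inside the cells to the chosen points.
We get three arcs in the disc which are disjoint apart from their common origin, so their endpoints come in the counterclockwise order $x,y,z$.
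As the points were arbitrary, the word is $xyz$.
By \eqref{eq:area}, $\Omega(x,y,z)$ is therefore the area of the set of $p$ for which all three cells meet $\sigma$.
In particular $\Omega(x,y,z)\geq0$.

\smallskip
$\bullet$ {\bf Triple faces.}
Suppose in addition that $x,y,z$ have three infinite cells in $M$ for some delays.
Distances are integers, so a small perturbation of the delays does not shrink these cells.
They are thus infinite for all $p$ in some generic triangle.
Follow a geodesic from one source to a distant vertex of its cell, until it first hits $\sigma$.
At this point $d_\Delta=d$ for this source, while $d_\Delta\geq d$ for the other two.
So all three cells in $\Delta$ meet $\sigma$, and $\Omega(x,y,z)\geq1/2$.

\smallskip
Now let $A(f)$ be the sum of $\beta(x,y)$ over the darts $(x,y)$ of the counterclockwise contour of a face $f\subset\Delta$.
By antisymmetry, $A(f)=0$ if $|f|\leq2$, and otherwise $A(f)$ is the sum of $\Omega$ over any triangulation of the polygon formed by the corners of $f$.
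Any three corners form a triangle in some triangulation.
Hence $A(f)\geq0$ for all $f$, and $A(f)\geq1/2$ if $f$ is triple.
In the sum over faces, the inner edges cancel.
Writing $x_i=\sigma(i)$ and using \eqref{eq:upper}, we get
\begin{equation*}
\sum_{f\subset\Delta}A(f)=\sum_{i=0}^{L-1}\beta(x_i,x_{i+1})=\sum_{i=0}^{L-1}\Omega(x_0,x_i,x_{i+1})\leq4\sum_{i=0}^{L-1}\min(i,L-i)\leq L^2\ ,
\end{equation*}
which proves the proposition.
\end{proof}

\section{From the isoperimetric inequality to a normed plane}\label{sec:rigid}

We now assume that $M$ is ergodic and parabolic, that $\E|f(\rho)|<\infty$, and that statement (b) of Theorem~\ref{thm:equiv} holds.
For a finite union of faces $Q$, let $S(Q)$ be the number of its faces which belong to $\cS$, and let
\begin{equation*}
W(Q)=\sum_{f\subset Q}|f|^2=\sum_{e\in Q}|f(e)|\ .
\end{equation*}
Since $\cS$ is non-empty, mass transport shows that its density $\delta=\langle\sum_{f\in\cS}1\rangle$ is positive.
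The letter $C$ denotes constants which do not depend on the scales $n$ and $k$ below.

\subsection{Wide quadrilaterals of small volume}\label{sec:quad}

A \emph{$k$-quadrilateral} is a closed disc $\Delta$ bounded by a simple cycle, together with a division of this cycle into four consecutive paths, called sides, such that every path in $\Delta$ joining opposite sides has length at least $k$.
We look for $k$-quadrilaterals which have volume $O(k^2)$ and are made of typical parts of $M$.

\begin{proposition}\label{prop:quad}
For arbitrarily large $k$ there is a random plane map $M_k$ with a distinguished $k$-quadrilateral $\Delta$ such that, for every measurable $h\geq0$,
\begin{equation}\label{eq:typical}
\E\sum_{e\in\Delta}h(M_k,e)\leq C\,k^2\,\E\,h(M,\rho)\ .
\end{equation}
\end{proposition}

We use the planar separator theorem with vertex costs \cite{Dji,ADGM} in the following form.
Let a finite planar graph have costs $c(v)\geq0$, and let $n>0$.
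One can delete vertices of total cost at most $Cn^{-1}\sum_vc(v)^2$ so that each remaining component satisfies $\sum c(v)^2\leq n^2$.
Here $C$ is an absolute constant.

\begin{proof}
$\bullet$ {\bf Cutting the map into pieces.}
Fix a large $n$.
Take the edge set given by $(\mathrm{D}_3)$ and discard every face incident to one of its edges.
For any $m$, the root face is discarded with probability at most $\PP(|f(\rho)|>m)+m\epsilon$.
We choose $m$ and then $\epsilon$ so that this is at most $1/n$.
The remaining faces form finite clusters in the dual graph.
In each cluster, apply the separator theorem with costs $|f|$, choosing uniformly among the admissible separators, and discard the separator too.
We call \emph{pieces} the clusters of faces which are left.

Each piece $Q$ has $W(Q)\leq n^2$.
Let $\partial Q$ be the set of edges with exactly one side in $Q$; the other side of such an edge lies in a discarded face.
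Since $\langle\sum_f|f|^2\rangle<\infty$, there is a constant $C_1$ independent of $n$ with
\begin{equation*}
\Big\langle\sum_Q|\partial Q|\Big\rangle\leq\Big\langle\sum_{f\ \mathrm{discarded}}|f|\Big\rangle\leq\frac{C_1}{n}\ .
\end{equation*}
Put $a=\delta/(4C_1)$, and call $Q$ \emph{rich} if $S(Q)\geq an|\partial Q|$.
The faces of $\cS$ lying in non-rich pieces have density at most $\delta/4$.
For $n$ large, so do the discarded faces.
As $S(Q)\leq n^2$, the density $\nu$ of rich pieces is at least $\delta/(2n^2)$.

\smallskip
$\bullet$ {\bf Filling the holes.}
Let $\hat Q$ be the union of $Q$ and of the finite dual components of its complement.
Both $\hat Q$ and its complement are connected in the dual graph, so $\hat Q$ is a disc bounded by a simple cycle contained in $\partial Q$.
For a rich piece,
\begin{equation*}
an|\partial Q|\leq S(Q)\leq n^2\qquad\hbox{and}\qquad S(Q)\leq S(\hat Q)\leq C_0|\partial Q|^2\ .
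\end{equation*}
Therefore $an/C_0\leq|\partial Q|\leq n/a$, which gives $S(Q)\geq a^2n^2/C_0$ and $S(\hat Q)\leq C_0n^2/a^2$.
So $\hat Q$ contains at most $C_0^2/a^4$ rich pieces.
Any two filled pieces are either nested or have no face in common.
Hence each face lies in $\hat Q$ for at most $C_0^2/a^4$ rich pieces $Q$.

Consider the map with a typical rich piece, that is, the probability law defined by
$\E^\circ g=\nu^{-1}\langle\sum_{Q\ \mathrm{rich}}g(M,Q)\rangle$.
Mass transport and the last bound give
\begin{equation}\label{eq:palm}
\E^\circ\sum_{e\in\hat Q}h(M,e)=\frac1\nu\,\E\Big[h(M,\rho)\,\#\{Q\hbox{ rich}:\rho\in\hat Q\}\Big]\leq C\,n^2\,\E\,h(M,\rho)\ .
\end{equation}

\smallskip
$\bullet$ {\bf An extremal cycle.}
Among the simple cycles of the closed disc $\hat Q$, choose one which maximizes $S(\Delta)/L^{3/2}$, where $L$ is its length and $\Delta$ is the disc it bounds.
Let $\mu$ be the maximum.
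Comparing with the boundary of $\hat Q$, we find $\mu\geq an|\partial Q|^{-1/2}\geq a^{3/2}n^{1/2}$.
Since $\mu L^{3/2}\leq C_0L^2$, we get $L\geq a^3n/C_0^2$.

For a closed walk $\omega$ in $\hat Q$, put $S(\omega)=\sum_{f\in\cS}\wind(\omega,f)$.
Decomposing $\omega$ into simple cycles and backtracked edges shows that $|S(\omega)|\leq\mu|\omega|^{3/2}$.
Divide $\partial\Delta$ into four sides of length at least $L/5$.
A path of length at most $L/20$ between opposite sides would split $\partial\Delta$ into two closed walks, of lengths at most $(t+\frac1{20})L$ and $(1-t+\frac1{20})L$ for some $t\in[\frac15,\frac45]$.
By additivity of $S$ and convexity, we would get
\begin{equation*}
1\leq\big(t+\tfrac1{20}\big)^{3/2}+\big(1-t+\tfrac1{20}\big)^{3/2}\leq\big(\tfrac14\big)^{3/2}+\big(\tfrac{17}{20}\big)^{3/2}<1\ .
\end{equation*}
So $\Delta$ is a $k$-quadrilateral with $k=\lfloor a^3n/(20C_0^2)\rfloor$.
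As $\Delta\subset\hat Q$, inequality \eqref{eq:typical} follows from \eqref{eq:palm}.
\end{proof}

\subsection{A stationary system of coordinates}

The distances to two adjacent sides of a quadrilateral provide coordinates $F$ on it.
The next lemma, proved in Appendix~\ref{app:grid}, gives an approximate inverse of $F$ whose stretch is controlled on average.

\begin{lemma}\label{lem:grid}
Let $\Delta$ be a $k$-quadrilateral.
There are a map $F$ from its vertices to $\{0,\dots,k\}^2$ and darts $X_z\in\Delta$ with tails $x_z$, indexed by $z\in\{1,\dots,k\}^2$, such that, for an absolute constant $C$:
\begin{itemize}
\item[$(\mathrm{G}_1)$] each coordinate of $F$ varies by at most $1$ along each edge of $\Delta$, and $F$ sends $\partial\Delta$ into the boundary of $[0,k]^2$;
\item[$(\mathrm{G}_2)$] $|F(x_z)-z|_\infty\leq|f(X_z)|$;
\item[$(\mathrm{G}_3)$] each dart $e$ equals $X_z$ for at most $C|f(e)|$ values of $z$;
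\item[$(\mathrm{G}_4)$] the sum of $d(x_z,x_{z'})$ over nearest neighbours $z,z'$ is at most $C(k^2+W(\Delta))$.
\end{itemize}
\end{lemma}

We now look at this structure from a uniform point of the grid.

\begin{proposition}\label{prop:chart}
There is a random plane map $M'$, equipped with darts $(X_z)_{z\in\Z^2}$ with tails $x_z$ and with a map $F:V(M')\to\Z^2$, such that:
\begin{itemize}
\item[$(\mathrm{S}_1)$] its law is invariant under the shifts $((X_z)_z,F)\mapsto((X_{z+y})_z,F-y)$, $y\in\Z^2$;
\item[$(\mathrm{S}_2)$] $F$ is $1$-Lipschitz for $|\cdot|_\infty$, $\E\,\#F^{-1}(0)<\infty$, and $\E\,d(x_0,x_z)<\infty$ for every $z$;
\item[$(\mathrm{S}_3)$] the law of $(M',X_0)$ is absolutely continuous with respect to that of $(M,\rho)$.
\end{itemize}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:grid} to the quadrilateral of Proposition~\ref{prop:quad}, and pick $Z$ uniformly and independently in $\{1,\dots,k\}^2$.
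Put $X^k_z=X_{Z+z}$ when this is defined, and $X^k_z=X_Z$ otherwise.
Put $F^k=F-Z$ on $\Delta$, with a cemetery value outside.
By $(\mathrm{G}_3)$ and \eqref{eq:typical}, for every $h\geq0$,
\begin{equation}\label{eq:dom}
\E\,h(M_k,X^k_0)\leq\frac{C}{k^2}\,\E\sum_{e\in\Delta}|f(e)|\,h(M_k,e)\leq C\,\E\big[|f(\rho)|\,h(M,\rho)\big]\ .
\end{equation}
Inequality \eqref{eq:typical} also gives $\E\,W(\Delta)\leq Ck^2$, and $\Delta$ has at most $W(\Delta)$ vertices.
Together with $(\mathrm{G}_4)$, this yields
\begin{equation}\label{eq:moments}
\E\,\#(F^k)^{-1}(0)\leq C\ ,\qquad\E\,d(x^k_0,x^k_z)\leq C\,|z|_1\ .
\end{equation}

By \eqref{eq:dom}, the laws of $(M_k,X_0^k)$ are all dominated by one finite measure, so they are tight for the local topology.
By $(\mathrm{G}_2)$, the variables $F^k(x^k_0)$ are tight.
The distance from $F(x_Z)$ to the boundary of the square thus tends to infinity in probability.
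By $(\mathrm{G}_1)$, with probability tending to one, any ball of fixed radius around $x_0^k$ lies in the interior of $\Delta$, and $F^k$ varies by at most $1$ along its edges.

Together with \eqref{eq:moments}, this shows that $(M_k,(X^k_z)_z,F^k)$ is tight for local convergence around $X^k_0$.
Take a subsequential limit.
Shifting by $y$ amounts to replacing $Z$ by $Z+y$, and the laws of these two variables are at total variation distance $O(1/k)$.
This gives $(\mathrm{S}_1)$.
Property $(\mathrm{S}_2)$ follows from \eqref{eq:moments} and Fatou's lemma.
The domination \eqref{eq:dom} passes to the limit and gives $(\mathrm{S}_3)$; in particular $M'$ is a plane map.
\end{proof}

\subsection{The limiting norm}\label{sec:norm}

We finally show that $M'$ is almost surely flat.
By $(\mathrm{S}_3)$, the map $M$ is then flat with positive probability, hence almost surely by ergodicity\footnote{Flatness does not depend on the root, and flat maps form an analytic set, which is universally measurable.}.
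This will prove (b)$\Rightarrow$(c).
We only use $(\mathrm{S}_1)$ and $(\mathrm{S}_2)$, which hold for almost every ergodic component of the action of $\Z^2$.
We may therefore assume that this action is ergodic.

Put $D(z,z')=d(x_z,x_{z'})$.
By Kingman's subadditive ergodic theorem, $D(0,nq)/n$ converges almost surely and in mean for every $q\in\Z^2$.
Since $|D(0,nq)-D(y,y+nq)|$ has expectation bounded in $n$, the limit is invariant under all shifts.
It is thus a constant, which we call $\|q\|$.
This function is symmetric, homogeneous and subadditive, so it extends to a seminorm on $\R^2$.
The field $\xi_z=F(x_z)-z$ is stationary, and
\begin{equation*}
D(0,z)\geq|F(x_z)-F(x_0)|_\infty\geq|z|_\infty-|\xi_z|_\infty-|\xi_0|_\infty\ .
\end{equation*}
Hence $\|\cdot\|\geq|\cdot|_\infty$, and we have a norm.

The stationary field $\#F^{-1}(z)$ has a mean $\lambda\in(0,\infty)$.
The pointwise ergodic theorem for $\Z^2$ gives $(\mathrm{F}_1)$.

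To prove $(\mathrm{F}_2)$, fix integers $N$ and $T$.
Call $z\in\Z^2$ \emph{good} if $F^{-1}(z)\subset B(x_z,T)$ and
\begin{equation*}
\big|D(z,z+y+nq)-n\|q\|\big|\leq n+T\qquad\hbox{for all } n\geq0\hbox{ and }y,q\in\{-N,\dots,N\}^2\ .
\end{equation*}
For fixed $N$, the probability that $0$ is good tends to $1$ as $T\to\infty$.

Let $z,z'$ be good, and put $n=\lfloor|z'-z|_\infty/N\rfloor$.
Suppose for instance that the first coordinate of $z'-z$ is the larger in absolute value.
We can then write
\begin{equation*}
z'-z=nq+y+mu\ ,
\end{equation*}
with $q=(\pm N,q_2)$, $|q_2|\leq N$, $|y|_\infty\leq N$, $u=(0,\pm1)$ and $0\leq m\leq n+N$.
Let $z''=z+nq=z'-y-mu$.
Goodness of $z$ gives $|D(z,z'')-n\|q\||\leq n+T$, and goodness of $z'$ gives $D(z',z'')\leq m(\|u\|+1)+T$.
Therefore, if $F(v)=z$ and $F(v')=z'$,
\begin{equation*}
\big|d(v,v')-\|z'-z\|\big|\leq C\Big(\frac{\|z'-z\|}{N}+N\Big)+4T\ ,
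\end{equation*}
where $C$ depends only on the norm.

Given $\epsilon$, take $N\geq C/\epsilon$ and let $V_\epsilon$ be the preimage under $F$ of the set of good points.
By the ergodic theorem, the other vertices have density $\E[\#F^{-1}(0);\,0\hbox{ is not good}]$ per unit area, which is arbitrarily small for $T$ large.
For such $T$, the set $F(V_\epsilon)$ is stationary and almost surely non-empty.
By the ergodic theorem again, the density of the points at distance more than $r$ from it tends to $0$ as $r\to\infty$.
So $(\mathrm{F}_2)$ holds for $C_\epsilon$ large enough.

\section{Coexistence in flat and in hyperbolic maps}\label{sec:coex}

\subsection{Four infinite cells in a flat map}\label{sec:four}

Here we prove (c)$\Rightarrow$(d).
Let $A_{s,r}$ be the set of vertices $x$ such that $B(x,s)$ contains four vertices whose cells, without delays, have at least $r$ elements each.
We claim that in every flat map there is an $s$ with
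\begin{equation}\label{eq:claim}
\inf_r\ \liminf_{R\to\infty}\frac{|A_{s,r}\cap B(o,R)|}{|B(o,2R)|}>0\ .
\end{equation}
This suffices.
Indeed, work with the vertex-rooted law, and let each $x\in A_{s,r}$ spread a unit mass uniformly on $B(x,R)$.
The mass received by $o$ is at least the ratio in \eqref{eq:claim}.
By Fatou's lemma, the lower limit has expectation at most $\PP(o\in A_{s,r})$.
If (d) failed, this probability would tend to $0$ as $r\to\infty$ for every $s$, contradicting \eqref{eq:claim}.

To prove \eqref{eq:claim}, we first choose unit vectors $z_1,z_2$ with $\|z_1\pm z_2\|<2$.
By continuity there are unit vectors with $\|z_1+z_2\|=\|z_1-z_2\|$; if the common value is $2$, we replace them by $(z_1\pm z_2)/2$.
With $z_3=-z_1$ and $z_4=-z_2$, there is then $\kappa>0$ such that
\begin{equation*}
\|z_i+z_j\|\leq2-\kappa\qquad(i\neq j)\ .
\end{equation*}
Below, the constants in $O(\cdot)$ depend only on the norm and on these vectors.
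Fix a small $\eta>0$, apply $(\mathrm{F}_2)$ with $\epsilon=\eta^3$, and fix $T>12C_\epsilon/\kappa$.
For $R$ large, the last condition of $(\mathrm{F}_2)$ provides vertices $a_i\in V_\epsilon$ with $\|F(a_i)-Rz_i\|\leq\eta R$.
Define
\begin{equation*}
g_i(p)=\inf_{v\in V_\epsilon}\big(d(v,a_i)+(1+\epsilon)\|p-F(v)\|\big)\ ,\qquad p\in\R^2\ .
\end{equation*}
This function is $(1+\epsilon)$-Lipschitz.
By $(\mathrm{F}_2)$, for all $p\in\R^2$ and $v\in V_\epsilon$,
\begin{equation}\label{eq:g}
\begin{split}
&\big|g_i(p)-\|p-F(a_i)\|\big|\leq\epsilon\|p-F(a_i)\|+C_\epsilon\ ,\\
&\big|g_i(F(v))-d(v,a_i)\big|\leq C_\epsilon\ .
\end{split}
\end{equation}
Consider the non-negative defect
\begin{equation*}
\zeta_i(p)=2(1+\epsilon)T-g_i(p-Tz_i)+g_i(p+Tz_i)
\end{equation*}
on the parallelogram $\Pi=\{tz_1+t'z_2:\ |t|,|t'|\leq\eta R\}$.

We bound its average by cutting $\Pi$ into segments $\{p_0+tz_i:\ |t|\leq\eta R\}$, with $\|p_0\|\leq\eta R$.
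The convex function $\psi(t)=\|F(a_i)-p_0+tz_i\|$ satisfies $\psi(-R)\leq2\eta R$ and $\psi(-\eta R)\geq(1-3\eta)R$.
Its slope on $[-\eta R,\eta R]$ is therefore at least $1-5\eta$.
By \eqref{eq:g}, for $R$ large,
\begin{equation*}
g_i(p_0-\eta Rz_i)-g_i(p_0+\eta Rz_i)\geq2\eta R\,(1-O(\eta))\ .
\end{equation*}
The integral of $g_i(p-Tz_i)-g_i(p+Tz_i)$ along the segment telescopes to $2T$ times the left-hand side, up to $O(T^2)$.
So the average of $\zeta_i$ on $\Pi$ is $O(\eta T)$ for $R$ large.

By Markov's inequality, $\zeta_i(p)\leq\kappa T/2$ for all four $i$, except on a fraction $O(\eta)$ of $\Pi$.
Except on a further fraction $O(\epsilon/\eta^2)=O(\eta)$, there are vertices $v_j\in V_\epsilon$ with $\|F(v_j)-p-Tz_j\|\leq C_\epsilon$ for $j=1,\dots,4$.
If $\eta$ is small, both properties hold on at least half of $\Pi$.
For such $p$ and $j\neq i$,
\begin{equation*}
g_i(p+Tz_j)\geq g_i(p-Tz_i)-(1+\epsilon)(2-\kappa)T\geq g_i(p+Tz_i)+\frac{\kappa T}{2}\ .
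\end{equation*}
By \eqref{eq:g} we have $|d(v_j,a_i)-g_i(p+Tz_j)|\leq3C_\epsilon$ for all $i,j$.
Our choice of $T$ thus gives $d(v_j,a_i)>d(v_i,a_i)$ for $j\neq i$.

The cell of $v_i$ therefore contains a geodesic to $a_i$, whose length tends to infinity with $R$.
The four vertices are within a distance $s$ of each other which depends on neither $R$ nor $r$.
Hence $v_1\in A_{s,r}\cap B(o,R)$ for $R$ large.
A given vertex serves as $v_1$ for a set of points $p$ of bounded area, so there are at least $cR^2$ such vertices, with $c>0$ independent of $r$.
With \eqref{eq:volume}, this proves \eqref{eq:claim} and completes the proof of Theorem~\ref{thm:equiv}.

\subsection{Arbitrarily many infinite cells in a hyperbolic map}\label{sec:hyp}

We assume that $K<\infty$ and show that $\chi\geq0$.
Make each vertex a source independently with probability $\tau$, and give the sources independent uniform delays in $[0,1)$.
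Their cells partition $V$ into connected sets.
These are finite, as one sees by letting each vertex send a unit mass to its source.
Call a face a \emph{junction} if it is incident to at least three cells.

\smallskip
$\bullet$ {\bf A fixed ball meets few cells.}
Suppose that $B(o,r)$ contains vertices $x_1,\dots,x_{K+1}$ from distinct cells, with sources $a_i$ and delays $c_i$.
Put $b_i=d(\cdot,a_i)+c_i$.
As in \eqref{eq:swap}, in the diagram with sources $x_i$ and delays $-b_i(x_i)$, each $a_i$ lies in the cell of $x_i$.
One of the cells of this diagram is finite.
Given $M$, only finitely many diagrams have $K+1$ sources in $B(o,r)$, since differences of distances to these sources are integers bounded by $2r$.
So some $a_i$ lies in a finite set which depends only on $(M,o)$ and $r$.
It follows that the probability that $B(o,r)$ meets more than $K$ cells tends to $0$ with $\tau$.

\smallskip
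$\bullet$ {\bf Junctions are rare.}
Three given cells are all incident to at most two common faces, because $K_{3,3}$ is not planar.
Mark a dart $e$ if $f(e)$ is a junction of degree at most $m$ and $B(e^-,2r+m)$ meets at most $K$ cells.
Let each marked dart $e$ send a unit mass to every dart with its tail in $B(e^-,r)$.
A marked dart sends at least $r$, and any dart receives at most $K^3m$.
Hence
\begin{equation*}
\limsup_{\tau\to0}\ \PP(f(\rho)\hbox{ is a junction})\leq\PP(|f(\rho)|>m)+\frac{K^3m}{r}\ .
\end{equation*}
Letting $r\to\infty$ and then $m\to\infty$, we see that the left-hand side vanishes.

\smallskip
$\bullet$ {\bf Euler's formula.}
A cell $\cC$ induces a finite connected plane graph.
Each bounded face of this graph is either a face of $M$ or a \emph{hole} containing other cells.
If there are $h(\cC)$ holes, the vertices, edges and faces of $M$ incident only to $\cC$ contribute $1-h(\cC)$ to the alternating sum.
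Each hole contains a cell adjacent to $\cC$.
A cell is adjacent to at most one cell which surrounds it, since two disjoint surrounding cycles are nested.
So the density of holes is at most that of cells.

Each edge between two different cells is shared equally between its two sides.
If $c(f)$ is the number of changes of cell along the contour of $f$, we obtain
\begin{equation*}
\chi=\Big\langle\sum_{\cC}\big(1-h(\cC)\big)\Big\rangle+\Big\langle\sum_{f:\,c(f)>0}\Big(1-\frac{c(f)}{2}\Big)\Big\rangle\ ,
\end{equation*}
and the first term is non-negative.
A face incident to exactly two cells has $c(f)=2$, since two disjoint connected sets cannot alternate around a face.
As $c(f)\leq|f|$, we conclude that $\chi\geq-\frac12\PP(f(\rho)\hbox{ is a junction})$.
Letting $\tau\to0$ gives $\chi\geq0$.
This completes the proof of Theorem~\ref{thm:main}.

\section{A comparison with explicit families of maps}\label{sec:examples}

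$\bullet$ {\bf Maps coupled to matter.}
The mated-CRT map with parameter $\gamma\in(0,2)$ is a triangulation of the plane with vertex set $\Z$ and finite expected degree, and its law is invariant under shifts of $\Z$.
It is therefore unimodular and parabolic.
The infinite spanning-tree-weighted map is a one-ended local limit of finite planar maps, and its root face degree has an exponential tail by self-duality \cite{Che}.
In both cases $|B(o,R)|=R^{d_\gamma+o(1)}$ almost surely, with $d_\gamma>2$ \cite[Theorem 1.6]{DG}.
Corollary~\ref{cor:growth} gives $K\leq2$.

\smallskip
$\bullet$ {\bf One and two infinite cells.}
The uniform infinite quadrangulation has $K=1$ \cite{CMM}.
For $K=2$, glue a complete binary tree to its mirror image along the leaves, and take the local limit as the depth grows.
This is a parabolic plane map in which a proportion $2^{-j}$ of the faces have degree $4j$.
It has exponential growth, so $K\leq2$.
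An inner vertex of one tree and its mirror image both have infinite cells, since each cell contains all the ancestors of its source.
Thus the bound in Corollary~\ref{cor:growth} is optimal.

\smallskip
$\bullet$ {\bf Large faces.}
Let $(L_j)_{j\in\Z}$ be independent, with $\PP(L_j\geq n)=1/n$ for $n\geq1$.
Keep all the horizontal edges of $\Z^2$.
Between rows $j$ and $j+1$, keep only the vertical edges whose abscissa lies in an independent uniform class modulo $L_j$.
This gives an ergodic parabolic plane map with $\E|f(\rho)|^\alpha<\infty$ for every $\alpha<1$.
For sources $(0,1),\dots,(0,k)$, each cell contains a whole row, so $K=\infty$.

This map is not flat.
With probability at least $1/(16R)$, two given consecutive rows are joined by no edge with abscissa in $[-R,R]$.
For fixed $\epsilon>0$, with probability bounded below as $R\to\infty$, this happens both above and below the origin within $\epsilon R$ rows.
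In that case $|B(o,R)|=O(\epsilon R^2)$.
This is incompatible with \eqref{eq:volume}, where the limit would be a deterministic positive constant by ergodicity.
So Theorem~\ref{thm:main} fails if one only assumes moments of all orders less than one.

\section{Conclusion}\label{sec:conclusion}

We have shown that the finiteness of Vorono\"\i\ cells observed in \cite{G17b} reflects a general rigidity of planar geometry.
Outside the hyperbolic and the flat classes, all but at most two of the cells of any finite set of sources are finite, whatever the universality class of the map.
Along the way, we found that a parabolic map with a Euclidean isoperimetric inequality has a normed plane as its scaling limit.

Our arguments leave three questions open.
They do not distinguish $K=1$ from $K=2$, and the doubled tree shows that superquadratic growth alone cannot do so; we expect $K=1$ for the maps coupled to matter in Section~\ref{sec:examples}.
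We do not know which values $K\geq4$ occur for graph distances, although Brito and Hoffman \cite{BH} obtained exactly four rays with real edge lengths.
Finally, our results are qualitative, and do not settle the conjecture of \cite{G17b} on the tail exponents of the finite volumes.

\appendix

\section{Construction of a grid in a quadrilateral}\label{app:grid}

We prove Lemma~\ref{lem:grid}.
Call the four sides left, bottom, right and top.
Let $F_1$ and $F_2$ be the distances within $\Delta$ to the left and to the bottom side, both truncated at $k$.
Then $F_1=k$ on the right side and $F_2=k$ on the top side, so $F=(F_1,F_2)$ satisfies $(\mathrm{G}_1)$.

Add a central vertex to each face of $\Delta$ and join it to all the corners.
This divides $\Delta$ into triangles, one for each dart $e\in\Delta$.
At the centre of a face, give each coordinate of $F$ its maximal value on that face, and extend $F$ affinely to each triangle.
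On the triangle of $e$, each coordinate oscillates by at most $|f(e)|/2$.

Fix $1\leq i\leq k$.
The level set $\{F_1=i-\frac12\}$ avoids all vertices and meets each triangle in at most one segment.
It is thus a disjoint union of simple loops and of simple arcs ending on the bottom and top sides.
It has an odd number of endpoints on the bottom side, so it contains an arc $U_i$ from bottom to top.

Any point where $F_1<i-\frac12$ can be joined to the left side without increasing $F_1$.
To see this, move within its triangle to a vertex of $M$ where $F_1$ is minimal on the triangle, and then follow a geodesic.
Such a point therefore lies on the left of $U_i$.
So the disjoint arcs $U_1,\dots,U_k$ are ordered from left to right.
In the same way we obtain disjoint arcs $H_j\subset\{F_2=j-\frac12\}$ running from the left side to the right side, ordered from bottom to top.

Let $p_{ij}$ be the first point of $H_j$, starting from the left, which lies on $U_i$.
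For fixed $j$, the points $p_{1j},\dots,p_{kj}$ appear in this order along $H_j$.
For fixed $i$, the points $p_{i1},\dots,p_{ik}$ also appear in this order along $U_i$.
Indeed, the initial parts of the arcs $H_j$ are disjoint crossings of the disc to the left of $U_i$, from the left side to $U_i$, so their endpoints have the same order as their starting points.

For $z=(i,j)$, let $X_z$ be a dart whose triangle contains $p_{ij}$.
Since $F(p_{ij})=z-(\frac12,\frac12)$, the bound on oscillations gives $(\mathrm{G}_2)$.
The image under $F$ of the triangle of $e$ lies within $|\cdot|_\infty$-distance $1$ of a segment of $|\cdot|_\infty$-length at most $|f(e)|/2$.
It thus contains at most $C|f(e)|$ points with half-integer coordinates, which gives $(\mathrm{G}_3)$.

Finally, if two triangles share a side, the tails of their darts are at distance at most $1$ in $M$.
For neighbouring $z$ and $z'$, the distance $d(x_z,x_{z'})$ is therefore bounded, up to an additive constant, by the number of triangles traversed by the portion of $H_j$ or $U_i$ between the two corresponding points.
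By the ordering established above, different portions of the same arc do not overlap.
The triangle of $e$ is traversed at most $|f(e)|$ times in total by the $2k$ arcs.
Summing over neighbouring pairs gives at most $Ck^2+\sum_{e\in\Delta}|f(e)|=Ck^2+W(\Delta)$, which is $(\mathrm{G}_4)$.

\end{document}
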